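\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wP}{\widehat{F}}
\title{On the value-distribution of symmetric fourth power $L$-functions without the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For primitive forms with real nebentypus, we prove that the second moment of the symmetric fourth power $L$-functions, averaged over the level, satisfies the Lindel\"of bound. It follows, with no unproved hypothesis, that $\log L(\Sym^4_f,\sigma)$ and its difference with $\log L(\Sym^2_f,\sigma)$ have limit distributions with explicit smooth densities for every $\sigma>1/2$.
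\end{abstract}

\section{Introduction and the statement of main results.}

Fix an integer $k\ge2$. The letter $q$ always denotes a square-free integer $>1$ with $q\equiv(-1)^k \pmod 4$, and $\chi_q=(\cdot/q)$. Let $H_k(q)$ be the set of primitive forms of weight $k$, level $q$ and nebentypus $\chi_q$. It has $q^{1+o(1)}$ elements. Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of $f\in H_k(q)$. For $p\nmid q$ write $\lambda_f(p)=\alpha_f(p)+\beta_f(p)$ with $\alpha_f(p)\beta_f(p)=\chi_q(p)$. At such a prime, $L(\Sym_f^r,s)$ has the Euler factor
\[
\prod_{h=0}^r\bigl(1-\alpha_f^{r-h}(p)\beta_f^h(p)p^{-s}\bigr)^{-1}.
\]
For $r=2$ and $r=4$ these $L$-functions are automorphic \cite{gj,kim}, of conductor $q$ and $q^2$ respectively. They are entire unless $f$ is of CM type.

Put
\[
\sideset{}{'}\sum_{f\in H_k(q)}A_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in H_k(q)}\frac{A_f}{\langle f,f\rangle},
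\qquad
\mathrm{Avg}\,A_f=\lim_{Q\to\infty}\frac1{\pi_k(Q)}\sum_{\substack{q\le Q\\ q:\mathrm{prime}}}\ \sideset{}{'}\sum_{f\in H_k(q)}A_f,
\]
where $\pi_k(Q)$ is the number of primes in the sum. When $A_f$ involves $\log L(\Sym^r_f,\sigma)$, we omit the forms for which this $L$-function has a zero or a pole on $[\sigma,\infty)$. The case $\Psi=1$ of our first theorem shows that these forms are negligible.

\begin{thm}\label{main}
Let $\sigma>1/2$ and $\xi\in\R$. There is an explicit $C^\infty$ function $\mathcal M_{\sigma,\xi}:\R\to\R_{\ge0}$ such that
\[
\mathrm{Avg}\,\Psi\bigl(\log L(\Sym_f^4,\sigma)-\xi\log L(\Sym_f^2,\sigma)\bigr)
=\int_\R\mathcal M_{\sigma,\xi}(u)\Psi(u)\frac{du}{\sqrt{2\pi}}
\]
whenever $\Psi$ is bounded and continuous, or is the characteristic function of an interval. If $\xi=0$, the inner sum over $H_k(q)$ already has this limit as $q\to\infty$ through the primes outside a set with $O(Q^{1-c})$ elements up to $Q$, where $c=c(\sigma)>0$.
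\end{thm}

The Generalized Riemann Hypothesis (GRH) is replaced here by the following estimate, whose proof takes up most of the paper.

\begin{thm}\label{moment}
For every $\ep>0$ there is a $B=B(\ep)$ such that, for all real $t$,
\[
\sum_{q\le Q}\ \sum_{f\in H_k(q)}\bigl|L(\Sym^4_f,\tfrac12+it)\bigr|^2\ll_{k,\ep}Q^{2+\ep}(1+|t|)^B .
\]
\end{thm}

In the level aspect this is the Lindel\"of hypothesis on average. The convexity bound gives $Q^{3+\ep}$.

\begin{cor}\label{zeros}
Fix $1/2<\sigma\le1$ and $t_0>0$. The number of $f\in\bigcup_{q\le Q}H_k(q)$ for which $L(\Sym^4_f,s)$ has a zero with $\Re s\ge\sigma$, $|\Im s|\le t_0$ is $O(Q^{2-(\sigma-1/2)/100+\ep})$.
\end{cor}

Limit theorems with a density function go back to Bohr and Jessen \cite{bj}, and were developed for families of characters by Ihara and Matsumoto \cite{im}. Matsumoto and Umegaki \cite{mu} treated $\log L(\Sym_f^{\mu},\sigma)-\log L(\Sym_f^{\mu-2},\sigma)$ in the level aspect under GRH, and asked for the density of a single logarithm. Lebacque, Matsumoto, Mine and Umegaki \cite{lmmu} found it for $r\le2$, again under GRH, and Mine \cite{mine} removed GRH for $r=1$.

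For general $r$, the available substitute for GRH is the density theorem of Kowalski and Michel \cite{km}, used at $s=1$ by Cogdell and Michel \cite{cm}. It gives information only close to $\Re s=1$. To reach all $\sigma>1/2$ one needs an absolute moment of Lindel\"of strength along the critical line. For $r=2$ see Iwaniec and Michel \cite{iwm}, Blomer \cite{bl}, and the density estimate of Yin \cite{yin}. For $r=3$, Huang and S\"odergren \cite{hs} recently evaluated the first moment at the central point in the spectral aspect. We know of no earlier second moment of Lindel\"of strength over a full space of cusp forms, in the level, weight or spectral aspect, for any $r\ge3$.

The idea of the proof is as follows. We enlarge the family to forms of an arbitrary level $n$, so that Kloosterman sums at the primes dividing $n$ become Gauss sums. The transformation law of the theta function then relates the mean of $L(\Sym^4_f,s)\lambda_f(N^2)$ at level $n$ to the mean of $L(\Sym^4_f,s)\lambda_f(n^2)$ at level $N$. Summing over $n\approx R$ produces an adjoint $L$-function of conductor $N$, whose functional equation replaces $R$ by $N/R$. With $N=m^2$ and $m\approx M$, the second moment at level $R$ is thus reflected to level $M^2/R$. By positivity we may take $R$ larger than $M$, and the resulting inequality improves itself.

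The exchange of level and twist is of the kind found by Blomer and Khan \cite{bk} for other $L$-functions, and theta functions also occur in Ginzburg's work \cite{gi} on $\Sym^4$. The geometric form of the adjoint functional equation goes back to Zagier \cite{za}; see also \cite{iwm} and Sakellaridis \cite{sa}. Enlarging a family in order to shorten its dual is Heath-Brown's device \cite{hb}.

Section 2 sets up the trace formula, and Section 3 constructs $\mathcal M_{\sigma,\xi}$. The key lemma is stated in Section 4 and, after local work in Section 5, is proved in Section 6. Sections 7 and 8 complete the proofs.

\begin{rem}
The case $\xi=1$ of Theorem \ref{main} is an unconditional counterpart of the case $\mu=4$ of the corollary in \cite{mu} on averages over prime levels. The family is not the same, since \cite{mu} has trivial nebentypus. There the conductor of $\Sym^4_f$ at prime level is $q^4$, which is too large for our method. We also obtain nothing for $r=3$ or $r\ge5$.
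\end{rem}

\section{Preparations.}

Let $\psi=\prod_v\psi_v$ be the standard character of $\mathbb A/\Q$, and use self-dual measures. We often omit the place $v$. For $x\in\Q_v^\times$ put
\[
g(x)=\mathrm{p.v.}\int_{\Q_v}\psi(xt^2)\,dt,\qquad g^-(x)=g(-x)\psi(-4x).
\]
Then $g(xt^2)=|t|^{-1}g(x)$, $g(x)g(-x)=|2x|^{-1}$, and $\prod_vg_v(x)=1$ for $x\in\Q^\times$. Let $p$ be odd and $\phi$ the Legendre symbol. If $v_p(x)$ is even, $g(x)=|x|^{-1/2}$. If it is odd, $g(yx)=\phi(y)g(x)$ for units $y$. We write $\one_i$ for the characteristic function of $\{v_p(x)=i\}$.

For $\varphi\in C_c^\infty(SL_2(\Q_v))$ define the orbital integral
\[
\Omega(x)=\frac{\psi(-2x)}{|x|}\iint\varphi\left(n(a)\begin{pmatrix}0&-x\\1/x&0\end{pmatrix}n(b)\right)\psi(a+b)\,da\,db,
\quad n(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},
\]
and $\delta_\pm(\Omega)=\int\varphi(\pm n(a))\psi(a)\,da$. As $|x|\to\infty$, the leading term of $\Omega$ is $\delta_+g+\delta_-g^-$. For $\Omega=\prod_v\Omega_v$, Kuznetsov's formula for $SL_2$ reads
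\begin{equation}\label{kuz}
\sum_{x\in\Q^\times}\Omega(x)+\delta_+(\Omega)+\delta_-(\Omega)=\int\prod_vJ_{\pi_v}(\Omega_v)\,d\pi .
\end{equation}
Here $\pi$ runs over the unitary cuspidal and Eisenstein representations of $GL_2(\mathbb A)$ up to twist. The local factor is $\sum_{\mathcal W}(\pi_v(\varphi)\mathcal W)(1)\overline{\mathcal W(1)}$, summed over a basis of the Whittaker model which is orthonormal for the Kirillov norm. It is non-negative for positive definite $\varphi$. It equals $\int\Omega(x)j_{\pi_v}(x)\,d^\times x$ for a Bessel function $j_{\pi_v}$ \cite{ba,bm}, so it depends only on $\Omega$. We abbreviate it to $J(\Omega)$.

We call $\pi_p$ unramified if some twist of it is. In that case we rescale $J$ by a factor $\asymp1$, so that it takes the value $1$ at the characteristic function of $SL_2(\Z_p)$. The measure $d\pi$ is given by reciprocals of adjoint $L$-values at $1$. In terms of the analytic conductor $C$, the mass of a cuspidal $\pi$ is $\gg C^{-\ep}$, and the density of the continuous part is $\ll C^\ep$.

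We need the following classical computation. Let $\varphi\left(\begin{smallmatrix}*&*\\ *&d\end{smallmatrix}\right)=\rho(d)$ on $\Gamma_0(p^a)\subset SL_2(\Z_p)$, with $\rho(d)=\rho(1/d)$. For $M,N\in\Z_p\setminus\{0\}$, the form
\[
|MN|^{-1}\sum_{\mathcal W}(\pi(\varphi)\mathcal W)(\mathrm{diag}(M,M^{-1}))\,\overline{\mathcal W(\mathrm{diag}(N,N^{-1}))}
\]
is $J$ of the normalized Kloosterman sum
\begin{equation}\label{kl}
x\longmapsto\int_{\Z_p^\times}\rho(t)\,\psi\Bigl(\frac{(Mt-N)^2}{ct}\Bigr)dt,\qquad c=\frac{MN}{x}\in p^a\Z_p .
\end{equation}
The integral is to be read as $1$ if $a=0$ and $c$ is a unit, and the function is $0$ if $c\notin p^a\Z_p$.

Let $\lambda_i$ be the function \eqref{kl} with $a=0$, $\rho=1$, $M=p^i$, $N=1$. Thus $\lambda_i=\one_i-p^{-1}\one_{i-1}$ for $i\ge1$. We have $J(\lambda_i)=\sum_{|j|\le i}z^j$ for unramified $\pi_p$, and $J(\lambda_i)=0$ otherwise. Here $z=z_p$ is the ratio of the Satake parameters, and $1\le|z|\le p^{7/32}$ by Kim and Sarnak \cite{kim}. Taking $N=p^j$ gives the Hecke product $\lambda_i*\lambda_j=\sum_{l=|i-j|}^{i+j}\lambda_l$.

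The enlarged family is defined by the functions
\[
\Omega_0=\lambda_0,\qquad \Omega_a=g\sum_{j\ge a}\one_{-j}\quad(a\ge1),\qquad h_a=h_a(\pi_p)=J(\Omega_a).
\]
For $p=2$ we only use $a\ge8$.

\begin{lem}\label{finite}
{\rm(i)} We have $h_a\ge0$. If $h_a\ne0$, the conductor exponent of $\Sym^4\otimes\det^{-2}$ of $\pi_p$ is at most $2a$ (at most $2a+O(1)$ if $p=2$).

{\rm(ii)} For the principal series attached to $(\mu_1,\mu_2)$ we have $h_a\ll p^{-a}$. The condition $h_a\neq0$ leaves $O(p^{[a/2]})$ possibilities for $\mu_1/\mu_2$ on $\Z_p^\times$.

{\rm(iii)} For odd $p$ we have $h_2\gg p^{-2}h_0$, and
\[
J(g\one_i)\ll p^{(i+1)/2}h_1\quad(i\ge1\text{ odd}),\qquad
J(\one_i)=\sum_{l=0}^ip^{-l}J(\lambda_{i-l})+O(ph_2)\quad(i\ge0).
\]
\end{lem}

\begin{proof}
Let $a\ge2$, and let $K\subset\Gamma_0(p^a)$ be the subgroup $d\equiv1\bmod p^b$, where $b=1$ ($b=3$ if $p=2$). By \eqref{kl} its characteristic function has orbital integral $\Omega_a$. The same holds for any larger $b\le a/2-1$. Hence, up to the rescaling above,
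\begin{equation}\label{sup}
h_a=\mathrm{vol}(K)\sup_{\mathcal W\ K\text{-fixed}}|\mathcal W(1)|^2/\|\mathcal W\|^2 .
\end{equation}
A $K$-fixed Kirillov function is constant on $(1+p^b\Z_p)^2$, so $h_a\ll p^{-a}$.

Suppose $h_a\ne0$, and decompose a fixed vector under the diagonal torus of $GL_2(\Z_p)$. This shows that a twist of $\pi_p$ has conductor exponent $\le a$ and central character of conductor exponent $\le b$. So the slopes of the adjoint parameter are $\le a/2-1$. For principal series and dihedral $\pi_p$, the representation $\Sym^4\otimes\det^{-2}$ has a trivial summand, and its conductor exponent is therefore $\le4\cdot a/2$. For special $\pi_p$ it is $4$. The remaining $\pi_p$ occur only for $p=2$, and are finite in number up to twist.

Let $a=1$. The group of matrices $\left(\begin{smallmatrix}\alpha&\beta/p\\ p\gamma&\delta\end{smallmatrix}\right)$ of determinant $1$, with $\alpha,\beta,\gamma,\delta\in\Z_p$, maps onto $SL_2(\mathbb F_p)$. Let $\omega$ be the Weil representation of this finite group in which $n(\beta/p)$ acts on the basis vector $e_t$ $(t\in\mathbb F_p)$ by $\psi(-\beta t^2/p)$. The function $\varphi=p^{-1}\langle\omega(\cdot)e_1,e_1\rangle$ is positive definite. It equals
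\[
p^{-1}g(1/p\gamma)\,\psi\bigl((2-\alpha-\delta)/p\gamma\bigr)
\]
if $p\nmid\gamma$. If $p\mid\gamma$, it equals $p^{-1}\psi(-\beta/p)$ when $\delta\equiv1\bmod p$, and $0$ otherwise. The first part has orbital integral $g\one_{-1}$ and the second has $\Omega_2$, so $h_1\ge0$.

The two constituents of $\omega$ belong to the quadratic characters of the split and the non-split torus. So if $h_1\ne0$, then up to twist $\pi_p$ is a depth zero principal series or supercuspidal representation whose projective inertia image has order $2$. The conductor exponent in (i) is then $2$.

Let $Q(M,N)$ be the form attached to \eqref{kl} with $a=1$, $\rho=\phi$. It is hermitian and positive semi-definite. By Sali\'e's evaluation, $Q(1,1)$ corresponds to $g+\phi(-1)g^-$ on $|x|\ge p$. Replacing $g$ by $g^-$ amounts to translating $\varphi$ by $-1$, so $Q(1,1)\in\{0,2h_1\}$. For the principal series just described it is $2h_1$, and it is $\asymp1/p$ as in \eqref{sup}. This completes (i) and (ii).

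Formula \eqref{kl} also shows that $Q(M,M)=Q(1,1)$, and that $Q(p^{i+1},1)=p^{-(i+1)/2}J(g\one_i)$ for odd $i$. The Cauchy--Schwarz inequality gives the bound for $J(g\one_i)$.

Finally let $F_a$ be the function \eqref{kl} with $\rho=1$, $M=N=1$. Then $F_2=g+g^-$ on $|x|\ge p^2$, so $J(F_2)\le2h_2$. Comparing the spaces of fixed vectors gives $h_0\le(p+1)J(F_1)$ and $J(F_1)\le pJ(F_2)$. Since $\one_i=\sum_{l\le i}p^{-l}\lambda_{i-l}-p^{-i}F_1$, the rest of (iii) follows.
\end{proof}

At $v=\infty$, the function $\psi(-2x)j_\pi(x)$ is a classical Bessel kernel in $4\pi|x|$, of order $\nu$ say. Put $T=T_\pi=1+|\nu|$. The standard bounds for Bessel functions, with \cite{kim} for the complementary series, give
\begin{equation}\label{bes}
\int_{|x|\asymp Z}|j_\pi|\,d^\times x\ll\min(Z^{-1/2},Z^{-1/4}),\qquad
j_\pi=c\,\overline{(g\pm g^-)}+O(T^2|x|^{-3/2}),
\end{equation}
the second for $|x|\ge T^2$, with an absolute constant $c>0$.

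\begin{lem}\label{infinite}
There are orbital integrals
\[
\Omega^y(x)=\rho_0(y)\,g(x)\,\omega_0(1/xy,1/x)\qquad(y>0),
\]
supported in $|x|>1$, with the following properties. The smooth function $\rho_0\ge0$ is $1$ near $0$ and vanishes for $y\ge1$. The smooth function $\omega_0$ is even and compactly supported in its first variable. The weight $H_y=J(\Omega^y)$ satisfies $0\le H_y\ll_Ay(1+yT^2)^{-A}$, and $H_y\gg y$ when $yT^2$ is sufficiently small.
\end{lem}

\begin{proof}
Let $\alpha\ge0$ be an even bump function near $0$, and $\beta\ge0$ a bump function near $1$. Define
\[
\Phi\left(n(t)\begin{pmatrix}1/d&0\\c&d\end{pmatrix}\right)=\psi(t)\,y^{-1/2}\alpha(c/y)\beta(d).
\]
The non-negative number $\sum_{\mathcal W}|\langle\mathcal W,\Phi\rangle|^2$ is $J$ of a convolution square. Its orbital integral is a positive constant times
\[
\iint b\Bigl(\frac1{xy},d,d'\Bigr)\psi\Bigl(x\frac{(d-d')^2}{dd'}\Bigr)\mathrm dd\,\mathrm dd',\quad
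b(t,d,d')=\frac{\beta(d)\beta(d')}{d}\int\alpha(c)\alpha\Bigl(\frac{cd'+t}{d}\Bigr)dc .
\]
Stationary phase gives the stated shape, with $\omega_0(t,0)\ge0$ and $\omega_0(0,0)>0$. We multiply by $\rho_0(y)$.

The support lies in $|x|\gg1/y$. So \eqref{bes} gives $H_y\ll y$ always, and $H_y=c'y+O(y^2T^2)$ with $c'>0$ when $yT^2$ is small. The Casimir operator acts on $\Phi$ through $c\partial_c$, $d\partial_d$ and one further derivative $\partial_c$. Each application therefore costs $O(1/y)$, which gives the decay in $yT^2$.
\end{proof}

Fix $p_0$ with $5p_0^{-1/16}<1/2$, and put $n_0=\prod_{p\le p_0}p^8$. Up to the end of Section 7, $n$ runs over the positive multiples of $n_0$. Put
\[
h(n)=\prod_ph_{v_p(n)}(\pi_p),\qquad
\langle A\rangle_Q=\frac1Q\sum_nn\int_{\mathrm{cusp},\ nT^2\le Q}h(n)A(n,\pi)\,d\pi .
\]
If we insert $\Omega^y\prod_p\Omega_{v_p(n)}$ in \eqref{kuz}, the sum over $x$ is empty. So $\int h(n)H_y\,d\pi\ll1$, and hence
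\begin{equation}\label{mass}
\langle1\rangle_Q\ll Q .
\end{equation}

For cuspidal $\pi$, let $L(s)=L(s,\pi)$ be the finite part of the $L$-function of $\Sym^4\otimes\det^{-2}$. By Kim \cite{kim} and Henniart \cite{he} it belongs to a self-dual isobaric representation of $GL_5$. It is holomorphic except for a possible pole of order $\le2$ at $s=1$. If $h(n)\ne0$, the functional equation and Lemma \ref{finite} give
\begin{equation}\label{fe}
|L(1-s)|\ll(nT^2)^{2\Re s-1}(1+|s|)^8|L(s)|\qquad(1/2\le\Re s\le2).
\end{equation}
Li \cite{li} proved that Rankin--Selberg $L$-functions are $\ll C^\ep$ at any fixed point to the right of $1$. Applied to our representation, this gives
\begin{equation}\label{li}
\prod_{p\nmid n}\bigl(1+A|z_p|^4p^{-1-\delta}\bigr)\ll_{A,\delta,\ep}(nT)^\ep\qquad(A,\delta>0).
\end{equation}

By the \emph{size} of a Dirichlet series at a point we mean the sum of the absolute values of its terms. Put
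\[
D_n(s)=\prod_{p\nmid n}\bigl(1+J(\lambda_2)p^{-s}\bigr).
\]
By \eqref{li}, both $L/D_n$ and $D_n/L$ have size $\ll(nT)^\ep$ in $\Re s\ge1/2+\ep$.

\section{The density function $\mathcal M_{\sigma,\xi}$.}

Let $\vartheta_p$ have the Sato--Tate distribution $\frac2\pi\sin^2\vartheta\,d\vartheta$ on $[0,\pi]$, let $\epsilon_p=\pm1$ with equal probability, and let all these variables be independent. Put
\[
G_p=-\sum_{|j|\le2}\log(1-e^{2ij\vartheta_p}p^{-\sigma})+\xi\sum_{|j|\le1}\log(1-\epsilon_pe^{2ij\vartheta_p}p^{-\sigma}),
\]
\[
\widetilde{\mathcal M}_{\sigma,\xi}(x)=\prod_p\mathbb E\,e^{ixG_p},\qquad
\mathcal M_{\sigma,\xi}(u)=\int_\R\widetilde{\mathcal M}_{\sigma,\xi}(x)e^{-ixu}\frac{dx}{\sqrt{2\pi}} .
\]

\begin{prop}\label{density}
For $\sigma>1/2$ the series $\sum_pG_p$ converges almost surely. The function $\mathcal M_{\sigma,\xi}$ is smooth and non-negative, and the sum has the distribution $\mathcal M_{\sigma,\xi}(u)\,du/\sqrt{2\pi}$.
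\end{prop}

\begin{proof}
The mean and the variance of $G_p$ are $O(p^{-2\sigma})$, which gives the convergence. Fix the sign $\epsilon_p$. As $p\to\infty$, the function $p^\sigma G_p$ tends, with all its derivatives, to a trigonometric polynomial of exact degree $2$ in $2\vartheta$. So for large $p$ the first five derivatives of $G_p$ have no common zero, and van der Corput's lemma gives $\mathbb E\,e^{ixG_p}\ll_p|x|^{-1/5}$. Hence $\widetilde{\mathcal M}_{\sigma,\xi}$ decays faster than any power, and Fourier inversion applies.
\end{proof}

\section{The key lemma.}

Let $\sigma_0$ be the infimum of the $\sigma>1/2$ with the following property: for every $\ep>0$ there is a $B$ such that
\begin{equation}\label{hyp}
\bigl\langle|(s-1)^2L(s)|^2\bigr\rangle_Q\ll Q^{1+\ep}(1+|s|)^B\qquad(\Re s\ge\sigma,\ Q\ge1).
\end{equation}
By \eqref{mass} and \eqref{li} we have $\sigma_0\le1$. We shall prove that $\sigma_0=1/2$. Suppose the contrary, and put $\delta=(\sigma_0-1/2)/4$.

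We use three complex variables $s,s',u$, and write
\[
w=s+u,\qquad X=p^{-s},\quad X'=p^{-s'},\quad U=p^{-u},\quad W=p^{-w}.
\]
The second moment corresponds to the local functions
\[
\Omega^+_\infty=\int_0^\infty\Omega^yy^u\,d^\times y,\qquad \Omega_p^+=\sum_{a\ge8}U^a\Omega_a\quad(p\le p_0),
\]
\[
\Omega_p^+=(\lambda_0+X\lambda_2)*(\lambda_0+X'\lambda_2)+\sum_{a\ge1}U^a\Omega_a\quad(p>p_0).
\]
Indeed $\prod_pJ(\Omega_p^+)=\sum_nn^{-u}h(n)D_n(s)D_n(s')$.

These functions have no exact symmetry, so we introduce a perturbation which has one. For $p>p_0$ put
\[
\bb_j=\sum_{l\ge0}X^l\one_{j+2l},\qquad \ell_j=g\sum_{l\ge0}(X/p)^l\one_{2l-j}\qquad(j\in\Z),
\]
\[
\Lambda_j=\sum_{l\ge0}X^l\lambda_{j+2l},\quad
\sA_a=\Omega_a+\frac Xp\ell_{a-2},\quad \sB_a=\sum_{j\ge a}X^j\Lambda_j,\quad \sL=\Lambda_0+\sB_2,
\]
where $j\ge0$ and $a\ge1$ in the second line. (For unramified $\pi_p$, $J(\sL)$ is $(1-X^2)(1-X^3)$ times the Euler factor of $L(s)$.) Define $c_j$ by
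\[
1+\sum_{j\ge1}c_j\tau^j=\frac{1+W(1+W)\tau+U\tau^2}{1-U\tau}.
\]
We set $\Omega_p^\natural=\Omega'+X'\Omega''$, where
\begin{align*}
\Omega'&=\frac{(1-XW+X^2W^2)\sL+(1+X+X^2)\bigl(U\sA_1+(1-X^2)\sum_{a\ge2}U^a\sA_a\bigr)}{(1-W^2)(1-XW)(1-XW^2)},\\
(1-W^2)\Omega''&=X^{-2}\sB_2+\frac1p\sum_{a\ge1}U^a\ell_{a-2}-\frac Xp\sum_{a\ge2}U^a\ell_{a-2}\\
&\qquad+\frac{XU^2}{1-XW^2}\Bigl(\sL-\sA_2+\sum_{j\ge1}c_j(\sA_j-\sA_{j+1})\Bigr).
\end{align*}
Let $\mathcal R$ be the region
\[
\Re s,\ \Re s'\ge\tfrac12+\delta,\qquad \Re(s+u),\ \Re(s'+u)\ge\tfrac34,\qquad \Re u\ge-\tfrac12 .
\]

\begin{lem}\label{compare}
For $p>p_0$ we have
\[
J(\Omega_p^\natural)=h_0\,(1+XJ(\lambda_2))(1+X'J(\lambda_2))(1+E_{p,0})+\sum_{a\ge1}U^ah_a\,(1+E_{p,a}),
\]
where the $E_{p,a}$ are power series in $X,X',U$ depending on $\pi_p$. In $\mathcal R$ their size is $\ll|z|^4p^{-1-2\delta}$ for $a=0$, and $\ll p^{-1/2}$ for $a\ge1$.
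\end{lem}

\begin{proof}
In $\mathcal R$ we have $|U^2/p|\le1$ and $|z^2X|\le p^{-1/16}$. Each of $|W^2|$, $|XW|$, $|XX'U^2|$, $|XU^2/p|$, $|X'U^2/p|$ is at most $p^{-5/4}$. In the sense of size,
\[
J(\sL)=h_0+XJ(\lambda_2)+O(|z^2X|^2h_0),\qquad X^{-2}J(\sB_2)=J(\lambda_2)+O(|z^4X|h_0).
\]

Next consider $U^ap^{-1}\ell_{a-2}$. Its part on $|x|=p^j$, with $j=a-2-2l\ge1$, is
\[
(XU^2/p)^l\,U^{j+2}p^{-1}(\Omega_j-\Omega_{j+1}).
\]
For its part on $|x|\le1$ we use Lemma \ref{finite}(iii). If $a$ is odd, this part contributes $(XU^2/p)^{(a-1)/2}\,O(Uh_1)$. If $a$ is even, it contributes $(XU^2/p)^{(a-2)/2}\,\bigl(O(U^2h_2)+O(U^2p^{-1}h_0)\bigr)$. In $\Omega_p^\natural$ each such function carries an extra factor $X$ or $X'$. So, after summing over $a$, these terms are admissible errors.

Finally $c_1=U(1+X+XW)$ and $c_j=U^{j-1}(1+c_1)$ for $j\ge2$. Hence $XX'U^2c_j$, divided by either $U^j$ or $U^{j+1}$, is a polynomial of size $\ll p^{-1/2}$. This disposes of the last line of $\Omega''$.
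\end{proof}

Call a smooth function $V$ supported in $[1/2,2]$ \emph{admissible} if its Mellin transform $\widetilde V(s)$ is divisible by $(s-1)^2(s-2/3)$. All implied constants below depend polynomially on finitely many derivatives of $V$. Put
\[
\mathcal I[Z]=\frac1{(2\pi i)^3}\iiint Z(s,s',u)\,\widetilde V(s)\overline{\widetilde V(\overline{s'})}\,M^{s+s'-1}R^u\,ds\,ds'\,du,
\]
taken over vertical lines far to the right.

Let $d$ be square-free and coprime to $n_0$, and let $S=\{\infty\}\cup\{p\mid n_0d\}$. Put
\[
Z_d=\int_{\mathrm{cusp}}\prod_{v\in S}J(\Omega_v^+)\prod_{p\notin S}J(\Omega_p^\natural)\,d\pi,\qquad
\mathcal K=(1-Y^{2-s'-2w})^2(1-Y^{1-2w}).
\]
The factor $\mathcal K$ will cancel two poles. In $\mathcal R$ the size of $1-\mathcal K$ is $\ll Y^{-\delta}$.

\begin{lem}[Key lemma]\label{key}
There is an absolute constant $C\ge1$ such that, for $R\ge M\ge1$ and $d\le Y$,
\[
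\mathcal I[\mathcal KZ_d]\ll Y^CR^\ep\bigl(R+(M^2/R)^{2\sigma_0}\bigr).
\]
\end{lem}

\section{Two local transforms.}

The first transform is
\[
(\theta\Omega)(x)=|4|\,g(x)|x|^s\int_{\Q_v}\Omega(-t^2/x)|t|^{-s}\psi(8t)\,dt .
\]
Write $\Phi=|x|^{-s/2}\Omega$ and $\Phi^\theta=|x|^{-s/2}\theta\Omega$. Then for each $\kappa\in\Q_v^\times$,
\begin{equation}\label{weil}
\Phi^\theta(\kappa m^2)=|4\kappa|\,g(\kappa)\int\Phi(-\kappa t^2)\psi(8\kappa mt)\,dt .
\end{equation}
By Fourier inversion, $\theta$ is an involution.

\begin{lem}\label{theta}
For $p>p_0$ we have $\theta\ell_j=X^j\bb_j$, $\theta\sA_a=\sB_a$ and $\theta\sL=\sL$. Moreover, with $\mathsf E=(1-W^2)^{-1}\sum_{a\ge0}W^a\lambda_a$,
\begin{align}
\theta\Omega'&=\sL*\mathsf E,\label{t0}\\
X^2\theta\Omega''&=\frac{\Omega_2+p^{-1}\sum_{a\ge1}W^a\one_{a-2}}{1-W^2}+\frac Xp\sum_{a\ge0}W^a\bb_a+XW^2\Lambda_0*\mathsf E.\label{t2}
\end{align}
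\end{lem}

\begin{proof}
For $\Omega=\ell_j$, the function $t\mapsto\Phi(-\kappa t^2)$ is a multiple of the characteristic function of a ball. So \eqref{weil} gives $\theta\ell_j=X^j\bb_j$. Since $\Lambda_j=\bb_j-p^{-1}\bb_{j-1}$ for $j\ge1$, and $g\one_{-j}=\ell_j-(X/p)\ell_{j-2}$, we get
\[
\theta\sB_a=\sum_{j\ge a}\bigl(\ell_j-(X/p)\ell_{j-1}\bigr)=\sA_a .
\]

Evaluating $\lambda_0$ from \eqref{kl}, we find
\[
\Lambda_0-\sA_2=\sum_{j\ge2}g^-\one_{-j}+\Bigl(1-\frac Xp\Bigr)\bb_0+\frac1p\sum_{y\in\mathbb F_p^\times}\phi(y(y+4))\,\psi(yx)\,\bb_{-1}.
\]
The function $\bb_0=\ell_0$ is fixed by $\theta$. Completing the square in $t$ shows that each $g^-\one_{-j}$ $(j\ge2)$ is fixed, and that $\psi(yx)\bb_{-1}$ is sent to $\phi(y)\psi(16x/y)\bb_{-1}$. The substitution $y\mapsto16/y$ then shows that the last sum is fixed. Hence $\theta\Lambda_0=\sL-\sA_2$ and $\theta\sL=\sL$.

Represent $\sum\beta_i\lambda_i$ by $\beta(t)=\sum\beta_it^i$. By the product rule for the $\lambda_i$, its Hecke product with $\sum W^a\lambda_a$ is represented by
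\begin{equation}\label{gen}
\frac{t(1+W)\beta(t)-W(1+t)\beta(W)}{(t-W)(1-Wt)} .
\end{equation}
Put $\tau=Xt$ and $\Delta=(1-\tau)(1-Xt^2)$. Then $X^j\Lambda_j$, $\sB_a$ and $\sL$ are represented by $\tau^j/(1-Xt^2)$, $\tau^a/\Delta$ and $(1-\tau+\tau^2)/\Delta$. For $\sL$, the expression \eqref{gen} equals
\[
\frac{(1-XW+X^2W^2)(1-\tau+\tau^2)+(1+X+X^2)\,U\tau\,(1-X^2U\tau)/(1-U\tau)}{(1-XW)(1-XW^2)\,\Delta},
\]
which proves \eqref{t0}. For $\Lambda_0$ it equals $(1+\sum c_j\tau^j)/((1-XW^2)(1-Xt^2))$. So the last line of $\Omega''$ gives the last term of \eqref{t2}. The other terms agree because $\one_j=\bb_j-X\bb_{j+2}$.
\end{proof}

From now on, $\beta_i$ and $\beta(t)$ refer to $\sL$, so that
\[
\beta(t)=\frac{1+X^3t^3}{(1-Xt^2)(1-X^2t^2)} .
\]

To define the second transform, put $\Theta=\theta\Omega$ and
\[
F(x)=|x|^{-w}\Theta(x),\qquad \wP(\mu)=\int F(x)\psi(-\mu x)\,dx,\qquad D=\mu(\mu+4).
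\]
Let $\eta_D$ be the quadratic character attached to $\sqrt D$. In terms of Tate's local factors, put
\[
\Gamma_v(w,D)=|D|^{1/2-w}\,\gamma(w,\eta_D,\psi)/\epsilon(\tfrac12,\eta_D,\psi),
\]
so that $\Gamma_v(w,D)\Gamma_v(1-w,D)=1$. Introduce the dual variables
\[
s^*=s,\qquad s'^*=s'+2w-1,\qquad w^*=1-w,\qquad u^*=w^*-s .
\]
The dual functions are defined by
\[
\wP^*(\mu)=\Gamma_v(w,D)\wP(\mu),\qquad \Theta^*=|x|^{w^*}F^*,\qquad \Omega^*=\theta\Theta^*.
\]

For odd $p$ and $E\in\Z_p$, let $r_j(E)$ be the number of square roots of $E$ modulo $p^j$, with $r_{-1}=0$. Put
\[
\cL(E)=(1-W^2)^{-1}\sum_{j\ge0}W^j\bigl(r_j(E)-r_{j-1}(E)\bigr),
\]
and $\cL(E)=0$ for $E\notin\Z_p$. This is the local factor of Zagier's series \cite{za}. It equals $L_p(w,\eta_E)$ if $v_p(E)\in\{0,1\}$, and
\begin{equation}\label{rec}
\cL(p^2E)=1+pW^2\cL(E)\qquad(E\in\Z_p).
\end{equation}
It follows that, for $E\ne0$, the quotient $\cL(E)/L_p(w,\eta_E)$ is a polynomial in $W$, and that $\Gamma_p(w,E)\cL(E)$ is $\cL(E)$ with $w$ replaced by $1-w$.

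\begin{lem}\label{exact}
For $\Omega=\Omega_p^\natural$ we have
\begin{equation}\label{hat}
\wP(\mu)=\sum_{i\ge0}\frac{\beta_i\,\cL(p^{2i}D)}{(pW)^i}+\frac{X'pW^2}{X^2}\sum_{\substack{l\ge0\\2l+v_p(\mu)\ge2}}\frac{X^l\cL(p^{4l-2}D)}{(pW)^{2l}} .
\end{equation}
Consequently the dual of $\Omega^\natural_p(s,s',u)$ is $\Omega_p^\natural(s,s'^*,u^*)$.
\end{lem}

\begin{proof}
First take $\Theta=\lambda_i*\mathsf E$ and $M=p^i$. In \eqref{kl} write $x=MN/p^j$ and integrate over $N\in\Z_p$, substituting $N=ty$. For $j\ge1$, the coefficient of $W^j$ in $(1-W^2)(pW)^i\wP(\mu)$ becomes
\[
p^j\int_{\Z_p^\times}\int_{\Z_p}\psi\bigl(t((M-y)^2-\mu My)/p^j\bigr)\,dy\,dt .
\]
This is $r_j(M^2D)-r_{j-1}(M^2D)$ if $M\mu\in\Z_p$, and $0$ otherwise. The same conclusion holds for $j=0$. So $\wP=(pW)^{-i}\cL(p^{2i}D)$, and \eqref{t0} gives the first sum in \eqref{hat}.

Likewise, for $j\geq1$ the Fourier transform of $g\one_{-j}$ is $r_j(\mu)-r_{j-1}(\mu)$ on $\Z_p$ and $0$ elsewhere. So the first term of \eqref{t2} gives $\cL(\mu)-1$ on $p\Z_p$ and $0$ elsewhere. By \eqref{rec} this is the term $l=0$. The other two terms of \eqref{t2} give, for each $l\ge1$, the function
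\[
X^lpW^2(pW)^{-2l}\bigl(1+pW^2\cL(p^{4l-4}D)\bigr)\quad\text{on } v_p(\mu)\ge2-2l,
\]
and \eqref{rec} applies again. The last assertion follows term by term from the functional equation of $\cL$.
\end{proof}

At the places of $S$ only qualitative information is needed. Say that a function has the \emph{germ} $\chi$ at $0$ if it equals $\chi(x)a(x)$ near $0$, with $a$ smooth (locally constant if $v$ is finite). At $\infty$ use $a(1/x)$ instead. Let $\mathcal V(s,u)$ and $\mathcal V'(s,w)$ be the spaces of smooth functions on $\Q_v^\times$ whose behaviour at $0$ and $\infty$ is a sum of the following germs, where $\eta$ runs over the characters with $\eta^2=1$:
\[
\begin{array}{c|c|c}
&\text{at }0&\text{at }\infty\\ \hline
\mathcal V(s,u)&\eta|x|^{s/2},\ |x|^s&g,\ g^-,\ g|x|^{-u}\\
\mathcal V'(s,w)&\eta|x|^{s/2},\ |x|^s,\ |x|^w&g,\ g^-
\end{array}
\]
We call $(s,w)$ \emph{generic} if its real part avoids the locally finite set of lines on which two exponents coalesce, or on which a gamma factor used below has a zero or a pole.

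\begin{lem}\label{bad}
Let $v\in S$ and $\Omega=\Omega_v^+$. For generic parameters,
\[
\Omega\in\mathcal V(s,u),\quad\Theta\in\mathcal V'(s,w),\quad\Theta^*\in\mathcal V'(s,w^*),\quad\Omega^*\in\mathcal V(s,u^*).
\]
The values of $\Omega$ and $\Theta$ are entire in the parameters. Those of $\Theta^*$ are holomorphic for $\Re s>0$, $\Re w^*>0$, and so are those of $\Omega^*$ if also $\Re(2w^*-s)>-1$.

Let the real parts be bounded. For $v=p$ the germs are valid outside $p^{-O(1)}\le|x|\le p^{O(1)}$. In that range the functions are invariant under $1+p^{O(1)}\Z_p$, and their values and germ coefficients are $\ll p^{O(1)}$. For $v=\infty$ all seminorms grow polynomially in $\Im s$ and decay rapidly in $\Im u$.
\end{lem}

\begin{proof}
The function $\Omega_v^+$ vanishes near $0$. For $v=p$ its germs at $\infty$ come from summing a geometric series. For $v=\infty$ and $\Re u<0$,
\[
\frac{\Omega_\infty^+(x)}{g(x)}=|x|^{-u}\int_0^\infty\omega_0(t,1/x)t^{-u}d^\times t-\int_0^\infty(1-\rho_0(y))\,\omega_0(1/xy,1/x)y^u\,d^\times y,
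\]
because $\omega_0$ is even in its first variable. Both integrals are smooth in $1/x$. They continue meromorphically in $u$, with rapid decay, by integration by parts.

We now use a standard consequence of Tate's local functional equation. The Fourier transform turns a generic quasi-character germ $\chi$ at $0$ into the germ $|\cdot|^{-1}\chi^{-1}$ at $\infty$, and conversely. A part which is smooth at $0$ corresponds to a part which decays rapidly at $\infty$.

Apply this to \eqref{weil}. The germs $\eta|x|^{s/2}$ are exactly the functions which are smooth at $t=0$. Since $g(x)g(-t^2/x)=|2t|^{-1}$, the transform $\theta$ exchanges the germ $g|x|^{-a}$ at $\infty$ with the germ $|x|^{s+a}$ at $0$. It preserves the germ $g^-$, by stationary phase at $t=-x$, because $|2x|g(x)^3/g(-x)$ is a constant sign. So $\theta$ exchanges $\mathcal V$ and $\mathcal V'$.

For the second transform we use Sweet's formula \cite[Appendix]{gs}, in the form
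\[
\int g(x)|x|^{-w}\psi(-\mu x)\,dx=c_v(w)\,\Gamma_v(w,\mu)^{-1},
\]
where $c_v(w)$ does not depend on $\mu$. For $v=\infty$ it is a gamma integral. The quotients $D/\mu$ near $\mu=0$ and $-D/(\mu+4)$ near $\mu=-4$ are squares. So at each of these two points $\wP$ has the germs $1$ and $\Gamma_v(w,D)^{-1}$. At $\infty$ it has the germs $\eta|\mu|^{w-1-s/2}$ and $|\mu|^{w-1-s}$, and there $D/\mu^2$ is a square.

Multiplication by $\Gamma_v(w,D)$ therefore gives the same list of germs with $w^*$ in place of $w$. Inverting the Fourier transform gives $\Theta^*\in\mathcal V'(s,w^*)$.

All these integrals are regularized at $\infty$ by integration by parts, or by stabilization if $v$ is finite. This introduces no poles. The singularities at finite points are $|x|^{s/2-w}$ and $|x|^{s-w}$ in $\wP$, then $|D|^{w^*-1/2}$ in $F^*$, then $|t|^{2w^*-s}$ and $|t|^s$ in $\Omega^*$. They are integrable in the stated ranges.

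Finally, there are only four Fourier transforms. For $v=p$ each changes radii, levels and bounds by $p^{O(1)}$. For $v=\infty$ each costs a polynomial in the parameters, by Stirling's formula.
\end{proof}

Holomorphic expressions formed from these functions satisfy such bounds at non-generic parameters as well, by the maximum principle.

\begin{lem}\label{weight}
Let $\Omega\in\mathcal V(s,u)$ satisfy the bounds of Lemma \ref{bad}, with $\Re s>1/2$ and $\Re u>0$. Then $\Omega$ is a series of orbital integrals. The corresponding series for $J(\Omega)$ converges absolutely, and
\[
J(\Omega)\ll T^{-2-2\Re u}\quad(v=\infty),\qquad J(\Omega)\ll p^{O(1)}\sum_{a\ge8}|U|^ah_a\quad(v=p).
\]
\end{lem}

\begin{proof}
Let $v=\infty$. Multiplying $\varphi$ by the $j$-th power of the lower left entry multiplies its orbital integral by $x^{-j}$. So the germs $g,g^-$ can be removed to any order by an orbital integral, for which $J\ll T^{-A}$. Cut the remainder into smooth dyadic pieces $|x|\asymp Z$. On each piece the Bessel operator costs $O(1+Z)$. By \eqref{bes}, a piece contributes $O(Z^{-1-\Re u}(1+T^2/Z)^{-A})$ if $Z\ge1$, and $O(Z^{\Re s/2-1/4}T^{-A})$ if $Z\le1$. Sum over $Z$.

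Let $v=p$, and let $A\ge8$ be a sufficiently large bounded integer. On $|x|\ge p^A$ the three germs are $\Omega_A$, its translate by $-1$, and
\[
U^A\Omega_A+\sum_{a>A}(U^a-U^{a-1})\Omega_a .
\]
The part of $\Omega$ on $p^{-A}<|x|<p^A$ is the orbital integral of a function of level $p^{O(1)}$ on the big cell. For $i\ge A$, the function $p^{-i}\eta\one_i$ is the orbital integral of the left translate by $\mathrm{diag}(p^i,p^{-i})$ of such a function.

So in these last two parts only representations with a twist of conductor $p^{O(1)}$ occur. For them the usual decay of Whittaker functions gives $J(\eta\one_i)\ll p^{O(1)+i/4}$, which is summable against $p^{-i\Re s/2}$. Also, the new vector in \eqref{sup} gives $h_a\gg p^{-O(1)}$ for some bounded $a\ge8$.
\end{proof}

\section{Proof of Lemma \ref{key}.}

Let $\Omega=\prod_{v\in S}\Omega_v^+\prod_{p\notin S}\Omega_p^\natural$, and form $\Theta$, $F$, $\wP$ and their duals place by place. Write $\Sigma(\Omega)=\sum_{x\in\Q^\times}\Omega(x)$. Until the final contour shifts, $\Re s$ is large and $\Re s'$ is larger still.

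By the product formula,
\[
\sum_{x\in\Q^\times}|\Omega(x)|\le2\sup_x|x|_\infty^{-3}|\Omega_\infty(x)|\ \prod_p\sum_{i\in\Z}p^{3i}\sup_{v_p(x)=i}|\Omega_p(x)| .
\]
So $\Sigma(\Omega)$ converges absolutely for large $\Re u$, and similarly $\Sigma(\Theta)$ does for large $\Re w$. For large $\Re u$ we apply \eqref{kuz} term by term to obtain
\begin{equation}\label{s1}
Z_d=\Sigma(\Omega)+\delta_+(\Omega)+\delta_-(\Omega)-\mathrm{Eis}(\Omega),
\end{equation}
where $\mathrm{Eis}$ is the continuous part of the spectral side.

Write $x=-\kappa m^2$ with $\kappa$ a square-free integer, and apply Poisson summation over $m\in\Q$. By \eqref{weil} and $\prod_vg_v(\kappa)=1$,
\begin{equation}\label{s2}
\Sigma(\Omega)=\Sigma(\Theta)+\mathcal N(\Theta)-\mathcal N(\Omega),\qquad
\mathcal N(\Omega)=\frac12\sum_\kappa\prod_v\lim_{m\to0}\frac{\Omega_v(\kappa m^2)}{|\kappa m^2|_v^{s/2}} .
\end{equation}
Next keep $\Re w$ large, and make $\Re s$ much larger than $\Re w$. Poisson summation over $x\in\Q$ gives
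\begin{equation}\label{s3}
\Sigma(\Theta)=\mathcal Z+\wP(0)+\wP(-4)-F(0),\qquad \mathcal Z=\sum_{\mu\in\Q\setminus\{0,-4\}}\wP(\mu).
\end{equation}
Both uses of Poisson's formula are legitimate. In the stated ranges, the adelic functions and their transforms are continuous and $\ll\prod_v\max(1,|\cdot|_v)^{-3}$, with an extra factor $|\kappa|_\infty^{-2}$ in the first case.

By \eqref{hat}, $\wP(\mu)$ is the partial Dirichlet $L$-function $L^S(w,\eta_D)$ times a holomorphic function. If $|\Re w|\le A$ and $\mu$ has height $H$, then $(w-1)\wP(\mu)\ll H^{O_A(1)-\Re s/2}$. Thus $\mathcal Z$ continues to $|\Re w|\le A$, with only a simple pole at $w=1$.

The functional equation of $L(w,\eta_D)$, whose root number is $1$, and Lemma \ref{exact} show that $\mathcal Z=\sum_\mu\wP^*(\mu)$ for $\Re w<1$. So we may move $w$ far to the left and apply \eqref{s3}, \eqref{s2}, \eqref{s1} in reverse order to the dual functions.

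In this way $\mathcal I[\mathcal KZ_d]$ becomes a sum of the integrals of $\mathcal K$ times
\begin{itemize}
\item the dual cuspidal sum $Z_d^*$,
\item the residue of $\mathcal Z$ at $w=1$,
\item the terms $\delta_\pm$, $\mathrm{Eis}$, $\mathcal N(\Theta)$, $\mathcal N(\Omega)$, $F(0)$, $\wP(0)$, $\wP(-4)$, and their duals.
\end{itemize}
Each is integrated over the lines on which it arose. We now move these lines separately. On the final lines, $\mathcal K$ and the places of $S$ cost $Y^{O(1)}$, with an absolute exponent. The rapid decay of $\widetilde V$ and of the factor at $\infty$ justifies all the shifts.

\medskip
\emph{The dual cuspidal sum.} By Lemmas \ref{compare}, \ref{exact}, \ref{bad}, \ref{weight} and \eqref{li},
\[
Z_d^*\ll Y^{O(1)}\sum_nn\int_{\mathrm{cusp}}h(n)\,\frac{|L(s)L(s'^*)|}{(nT^2)^{1+\Re u^*-\ep/2}}\,d\pi .
\]
The poles at $s=1$ and $s'^*=1$ are cancelled by $\widetilde V$ and $\mathcal K$. By \eqref{hyp} and the Cauchy--Schwarz inequality, we can move to $\Re s=\Re s'^*=\sigma_0+\ep$, $\Re u^*=1+\ep$. Up to $O(\ep)$, this means $\Re u=-2\sigma_0$ and $\Re s'=3\sigma_0+1$. The contribution is $\ll Y^{O(1)}R^{O(\ep)}(M^2/R)^{2\sigma_0}$.

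\medskip
\emph{The other terms.} We move them to the following real parts, perturbed by $O(\ep)$ so that they are generic and the series below converge. Dual terms are moved to the same points in the dual variables.
\[
\begin{array}{c|c}
\text{term}&(s,s',w)\\ \hline
\delta_\pm&(1/2,\,1/2,\,3/2)\\
\mathrm{Eis},\ \ \mathrm{Res}_{w=1}\mathcal Z&(1,\,1,\,1)\\
\mathcal N(\Theta)&(2/3,\,2/3,\,4/3)\\
\mathcal N(\Omega)&(1/3,\,4/3,\,2/3)\\
F(0)&(1,\,2,\,0)\\
\wP(0),\ \wP(-4)&(3/10,\,7/5,\,3/5)\\
\text{their residues at }w=1&(1/2,\,1,\,1)
\end{array}
\]
At each point $s'+w=2$ and $u\le1$. The same is true for the dual terms, since $s'^*+w^*=s'+w$ and $u=1-w^*-s$. Hence $M^{s+s'-1}R^u=M(R/M)^u\le R$. It remains to show that these points can be reached.

At a place of $S$, the germs in Lemma \ref{bad} give the following ranges of holomorphy, inside $\Re s>0$, $\Re w>0$. The factor of $\delta_\pm$ is holomorphic for $\Re u>0$. By \eqref{weil} at $m=0$, those of $\mathcal N(\Theta)$ and $\mathcal N(\Omega)$ are holomorphic for $\Re(2w-s)>0$. That of $F(0)$ is holomorphic for $\Re s>2\Re w$, and those of $\wP(0)$, $\wP(-4)$ for $1/2<\Re w<1+\Re s/2$. Each range is convex and contains both the initial and the final point.

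We turn to the primes outside $S$. The symbol $\varpi$ stands for a quantity which is $O(p^{-1-\ep})$ at the point concerned. When computing $\mathcal N$, note that $\bb_j$ has the limit $X^{-j/2}$ and $\ell_j$ has the limit $(X/p)^{j/2}|\kappa|^{1/2}g(\kappa)$ if $v_p(\kappa)\equiv j\pmod2$. Otherwise both limits are $0$.

(a) The local factor of $\delta_\pm$ is $1+O(|U|+|XW|+|W|^2)=1+\varpi$.

(b) By Lemmas \ref{finite}(ii), \ref{compare} and \ref{weight}, $\mathrm{Eis}$ is bounded by $Y^{O(1)}$ times the convergent series $\sum_nn^{-1-\ep/2}\sum_{r^2\mid n}r$.

(c) The residue of $\mathcal Z$ comes from square $D$, that is, from $\mu=(a-b)^2/ab$ with coprime integers $a,b$. At $w=1$ we have $\cL(E)=(1-1/p)^{-1}$ for every square $E\in\Z_p$. So by \eqref{hat} the local factor of the residue is
\[
1+\varpi\ \ \text{if } p\nmid ab(a-b),\qquad O(1)\ \ \text{if } p\mid a-b,\qquad O\bigl((i+1)|X|^{\lceil i/2\rceil}\bigr)\ \ \text{if } p^i\,\|\,ab .
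\]
At $v\in S$ it decays like $\max(1,|\mu|_v)^{-\Re s/2}$. Hence the sum over $a,b$ converges for $\Re s>1$.

(d) The local factor of $\mathcal N(\Theta)$ is $(1-X)^{-1}+\varpi$ if $p\nmid\kappa$, and $\varpi$ if $p\mid\kappa$. Indeed the largest of the other terms are $X^{3/2}$, $UX^{1/2}$ and $X'/pX$. So $\mathcal N(\Theta)$ is $\zeta^S(s)$ times an absolutely convergent series, and $\widetilde V$ cancels the pole.

(e) The local factor of $\mathcal N(\Omega)$ is $(1-X)^{-1}+\varpi$ if $p\nmid\kappa$, and
\[
X^{3/2}(1-X)^{-1}+\varpi+\varpi\,|\kappa|^{1/2}g(\kappa)
\]
if $p\mid\kappa$. The $\varpi$ do not depend on $\kappa$, and their largest terms are $U(X/p)^{1/2}$ and $X'/X$. Write $\kappa=\kappa_0\kappa_1\kappa_2$, where $\kappa_0$ consists of the sign and the primes in $S$, and $\kappa_1$ consists of the primes at which the last summand is chosen.

For fixed $\kappa_0\kappa_1$, the factors at $S$ and at $p\mid\kappa_1$ depend on $\kappa_2$ through quadratic characters $\eta=\eta_0\,(\cdot/\kappa_1)$, with $\eta_0$ of modulus $n_0d$. For each $\eta$, the sum over $\kappa_2$ is $\zeta(s)L(3s/2,\eta)$ times a holomorphic factor which is $O((d\kappa_1)^{\ep/2})$. The poles are cancelled by $\widetilde V$. The remaining sum over $\kappa_1$ converges, because
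\[
\sum_{\kappa_1\le K}|L(3s/2,\eta)|\ll K^{1+\ep/4}(d|s|)^{O(1)}\qquad(\Re s>1/3),
\]
away from the pole, by the fourth moment bound for quadratic characters in \cite{hb}.

(f) The local factor of $F(0)$ is the coefficient of the germ $|x|^w$ in $\Theta_p$. By Lemma \ref{theta} and the residue of \eqref{gen} at $t=1/W$, it is
\[
\frac1{1-W^2}\left(\frac{(1-W/p)(1-X^2)(1-X^3)}{\prod_{|j|\le2}(1-XW^j)}+O\Bigl(\Bigl|\frac{X'W^2}{X^2}\Bigr|\Bigl(\frac1p+|X|\Bigr)\Bigr)\right)=\frac{1+\varpi}{1-W^2}.
\]
The pole of $\zeta(2w)$ is cancelled by $\mathcal K$. The same holds for $\zeta(2w^*)$.

(g) Since $\cL(0)=(1-pW^2)^{-1}$, the local factors of $\wP(0)$ and $\wP(-4)$ are
\[
\frac{\beta(1/pW)+O(|X'pW^2X^{-2}|)}{1-pW^2}.
\]
We first move $w$ to $3/5$, crossing the pole of $\zeta(2w-1)$, and then move $s$ and $s'$. At the final point the numerator is $1+\varpi$. In the residue it is $\beta(1)+\varpi=(1-X)^{-1}+\varpi$, and $\widetilde V$ cancels the pole of $\zeta(s)$.

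This proves Lemma \ref{key}. \qed

\section{Completion of the proof of Theorem \ref{moment}.}

For admissible $V$ put
\[
P_n(M)=\frac1{2\pi i}\int D_n(s)\widetilde V(s)M^{s-1/2}ds,\qquad
\mathcal S(R,M)=\Bigl\langle\sup_{M\le M'\le2M}|P_n(M')|^2\Bigr\rangle_R .
\]
Note that $P_n(M)=0$ for $M<1/2$. Put $e_0=2\sigma_0$, $\varkappa=(e_0-1)/(4(C+2))$ and $\varrho=\varkappa\delta$. Let $I(e)$ be the assertion that, for all admissible $V$, all $\ep>0$ and all $R,M\ge1$,
\begin{equation}\label{Ie}
\mathcal S(R,M)\ll(RM)^\ep\bigl(RM^{e_0-1-\varrho}+M^{e_0}(R/M)^e\bigr).
\end{equation}
Moving the line to $\Re s=\sigma_0+\ep$ and using \eqref{hyp} proves $I(1)$. It also proves \eqref{Ie} for every $e\le1$ when $R\le M$.

\begin{lem}\label{step}
If $-1/2\le e\le1$, then $I(e)$ implies $I(e-\varrho)$.
\end{lem}

\begin{proof}
Let $R\ge M$ and $Y=\min(R/M,M)^\varkappa$. For a family of series $E=E(n,\pi;s,s',u)$, put
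\[
\mathcal P[E]=\mathcal I\Bigl[\sum_nn^{-u}\int_{\mathrm{cusp}}h(n)J(\Omega_\infty^+)D_n(s)D_n(s')\,E\,d\pi\Bigr].
\]
Then $\mathcal P[1]=\sum_n\int h(n)H_{n/R}|P_n(M)|^2d\pi$. The derivative $M\partial_MP_n$ is again of the form $P_n$, with another admissible $V$. So by Lemma \ref{infinite} and Sobolev's inequality it suffices to bound $\mathcal P[1]$.

Write $E_p=E_{p,v_p(n)}$ for $p>p_0$. Expanding $\prod_p((1+E_p)-E_p)$, we get
\[
1=\sum_d\prod_{p\mid d}(-E_p)\prod_{p\nmid d}(1+E_p)=E_{\le Y}+E_{>Y},
\]
split according to the size of $d$. By Lemma \ref{compare},
\[
\mathcal P[\mathcal KE_{\le Y}]=\sum_{d\le Y}\sum_{d_1\mid d}\mu(d/d_1)\,\mathcal I[\mathcal KZ_{d_1}].
\]
By Lemma \ref{key} and the choice of $Y$, this is
\begin{equation}\label{part1}
\ll R^\ep\bigl(RM^{(e_0-1)/4}+M^{e_0}(R/M)^{-3/4}\bigr).
\end{equation}

The remainder $E=1-\mathcal K+\mathcal KE_{>Y}$ is a series $\sum c\,m^{-s}m'^{-s'}r^{-u}$ with real $m,m',r\ge1$. By Lemma \ref{compare}, Rankin's trick and \eqref{li}, its size in $\mathcal R$ is $\ll Y^{-\delta}(nT)^\ep$. One of its terms contributes
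\[
c\,(mm')^{-1/2}\,h(n)H_{nr/R}\,P_n(M/m)\overline{P_n(M/m')}
\]
to $\mathcal P[E]$. This vanishes unless $m,m'\le2M$ and $r\le R$. Divide these ranges into dyadic blocks. In a block, $\sum|c|\ll Y^{-\delta}(nT)^\ep m^{\sigma}m'^{\sigma'}r^{u}$ for every real point $(\sigma,\sigma',u)$ of $\mathcal R$.

We apply the upper bound for $H$, cutting $nT^2$ dyadically beyond $R/r$, and then the Cauchy--Schwarz inequality and $I(e)$. The two terms of \eqref{Ie} are $R^{u_i}M^{2\sigma_i-1}$, with
\[
(\sigma_1,u_1)=(\sigma_0-\varrho/2,\,1),\qquad(\sigma_2,u_2)=((1+e_0-e)/2,\,e).
\]
We obtain four terms, indexed by $i,j\in\{1,2\}$. The points $(\sigma_i,\sigma_j,(u_i+u_j)/2)$ lie in $\mathcal R$, because $\sigma_i\geq1/2+\delta$, $\sigma_i+u_i/2\ge1$ and $u_i\ge-1/2$. If we use this point for the term $(i,j)$, the powers of $m,m',r$ cancel. Therefore
\begin{equation}\label{part2}
\mathcal P[E]\ll Y^{-\delta}R^\ep\bigl(RM^{e_0-1-\varrho}+M^{e_0}(R/M)^e\bigr).
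\end{equation}
If $R\le M^2$, then $Y^{-\delta}=(R/M)^{-\varrho}$. Otherwise $Y^{-\delta}=M^{-\varrho}$, and \eqref{part2} is $\ll R^{1+\ep}M^{e_0-1-\varrho}$. Together with \eqref{part1}, this gives $I(e-\varrho)$.
\end{proof}

Finitely many steps give $I(-1/2)$, and one more gives $I(-1/2-\varrho)$. Let $P(M)$ be defined like $P_n(M)$, with $L$ in place of $D_n$. Since $L/D_n$ has size $\ll(nT)^\ep$, the block argument above shows that the same bound holds for $\langle|P(M)|^2\rangle_R$.

The function $P$ does not depend on $n$. By Lemma \ref{finite}(iii), $np^2h(np^2)\gg nh(n)$ for each prime $p\nmid n$. Summing over $p\le(R/Q)^{1/2}$ gives
\[
\langle|P(M)|^2\rangle_Q\ll R^\ep(R/Q)^{1/2}\langle|P(M)|^2\rangle_R\qquad(R\ge Q).
\]
(This is trivial if $R/Q\le R^\ep$.) Taking $R=QM^{\varrho/2}$, we obtain
\begin{equation}\label{short}
\langle|P(M)|^2\rangle_Q\ll(QM)^\ep\,QM^{e_0-1}\bigl(M^{-\varrho/4}+(M/Q)^{3/2+\varrho}M^{-\varrho^2/2}\bigr).
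\end{equation}
On the other hand, move the line in $P(M)$ to $\Re s=1-\sigma_0-\ep$. Then \eqref{fe} and \eqref{hyp} give
\begin{equation}\label{long}
\langle|P(M)|^2\rangle_Q\ll(QM)^\ep\,QM^{e_0-1}(Q/M)^{2e_0-2}.
\end{equation}
Use \eqref{short} if $M/Q\le M^{\varrho^2/8}$, and \eqref{long} otherwise. Since $e_0>1$, there is a $c>0$, independent of $\ep$, such that
\[
\langle|P(M)|^2\rangle_Q\ll Q^{1+\ep}M^{e_0-1-2c}\qquad(Q,M\ge1).
\]

Now $\widetilde V(s)L(s)=\int_0^\infty P(M)M^{1/2-s}d^\times M$. By Minkowski's inequality,
\[
\langle|\widetilde V(s)L(s)|^2\rangle_Q\ll Q^{1+\ep}\qquad(\Re s\ge\sigma_0-c/2).
\]
Given $s_1$, take $\widetilde V(s)=(s-1)^2(s-2/3)\widetilde V_0(s-s_1)$, with a fixed $V_0$ satisfying $\widetilde V_0(0)=1$. This costs a power of $1+|s_1|$. The factor $s-2/3$ is removed by the maximum principle. So \eqref{hyp} holds to the left of $\sigma_0$, a contradiction. Hence $\sigma_0=1/2$.

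Finally let $f\in H_k(q)$ generate $\pi$, and let $n$ be the least common multiple of $q$ and $n_0$. Since $\chi_q^2=1$, we have $L(s,\pi)=L(\Sym^4_f,s)$. The proof of Lemma \ref{finite} gives $h_1\asymp1/p$ for $p\mid q$, $p>p_0$, and \eqref{sup} gives $h_8\gg1$ for $p\le p_0$. So $nh(n)\gg q^{-\ep}$.

The mass of $\pi$ is $\gg q^{-\ep}$, and at most $q^{o(1)}$ forms in $H_k(q)$ are twists of each other. Therefore \eqref{hyp} gives the bound of Theorem \ref{moment} on $\Re s=1/2+\ep$. By \eqref{fe} it holds on $\Re s=1/2-\ep$, with a loss of $Q^{4\ep}$. The Phragm\'en--Lindel\"of principle completes the proof. \qed

\section{Completion of the proof of Theorem \ref{main}.}

Let $Q/2<q\le Q$ and $r\in\{2,4\}$. The bound of Theorem \ref{moment} also holds for $r=2$ (compare \cite{bl}). Indeed the conductor is then $q$, so the approximate functional equation involves only $\lambda_f(m^2)$ with $m^2\le q^{1+\ep}(1+|t|)^{O(1)}$, and the spectral large sieve applies.

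The harmonic weights are $q^{-1+o(1)}$ \cite{hl}. There are $O(Q^{3/2+\ep})$ CM forms in our range, and we discard them whenever an $L$-function is involved. Since $\chi_q$ is primitive there are no old forms, and Petersson's formula with Weil's bound gives
\begin{equation}\label{pet}
\sideset{}{'}\sum_{f\in H_k(q)}\lambda_f(m)\overline{\lambda_f(n)}=\delta_{m,n}+O(mn/q).
\end{equation}

Write $1/L(\Sym^r_f,s)=\sum\mu_f(m)m^{-s}$. Put $N=Q^{1/100}$ and
\[
M_f(s)=\sum_{m\le N}\mu_f(m)m^{-s},\qquad E_f(s)=L(\Sym_f^r,s)M_f(s)-1 .
\]
Factor $m=m_1m_2$, where $m_1$ is the product of the primes $p\nmid q$ dividing $m$ exactly once. Then $\mu_f(m)=\mu(m_1)\lambda_f(m_1^r)\mu_f(m_2)$, with $\mu_f(m_2)\ll m_2^\ep$. Apply Minkowski's inequality in $m_2$ and \eqref{pet} in $m_1$. This gives $\sum'|M_f(1/2+it)|^2\ll Q^\ep$.

By Theorem \ref{moment} and the Cauchy--Schwarz inequality, $\sum_q\sum_f|E_f(s)|\ll Q^{2+\ep}(1+|s|)^B$ on $\Re s=1/2$. On $\Re s=A$, with $A$ large, the same sum is $\ll Q^{2+\ep}N^{1-A}$. The three lines theorem and Cauchy's formula give
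\begin{equation}\label{moll}
\sum_{Q/2<q\le Q}\ \sum_f\ \sup_{s\in K}|E_f(s)|\ll Q^{2+\ep}N^{1/2-\sigma}
\end{equation}
for each compact set $K\subset\{\Re s\ge\sigma\}$. Since $E_f=-1$ at a zero, Corollary \ref{zeros} follows.

Now let $q$ be prime. By \eqref{moll} there is a $c>0$ with the following property. For all but $O(Q^{1-c})$ levels $q$, and apart from forms of total weight $O(Q^{-c})$, the function $L(\Sym^r_f,s)$ has no zero or pole on $[\sigma,\infty)$, and
\begin{equation}\label{approx}
L(\Sym^r_f,\sigma)M_f(\sigma)=1+O(Q^{-c}).
\end{equation}
Let $L_y$ be the product of the Euler factors at $p\le y$, evaluated at $\sigma$. We apply the factorization $m=m_1m_2$ to the $m$ having a prime factor $>y$. Since $\sigma>1/2$, this gives
\begin{equation}\label{trunc}
\lim_{y\to\infty}\limsup_{q\to\infty}\ \sideset{}{'}\sum_{f\in H_k(q)}|M_f(\sigma)-L_y^{-1}|^2=0 .
\end{equation}

Write $\alpha_f(p)/\beta_f(p)=e^{2i\vartheta_f(p)}$. Then
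\[
\lambda_f(p^{2l})=\chi_q(p)^l\sum_{|j|\le l}e^{2ij\vartheta_f(p)} .
\]
By \eqref{pet}, the numbers $\cos2\vartheta_f(p)$, $p\le y$, tend jointly in distribution to the $\cos2\vartheta_p$ of Section 3 as $q\to\infty$. The Satake parameters of $\Sym^4_f$ are $e^{2ij\vartheta_f(p)}$ with $|j|\le2$, and those of $\Sym^2_f$ are $\chi_q(p)e^{2ij\vartheta_f(p)}$ with $|j|\le1$. On average over $q$, the signs $\chi_q(p)$, $p\le y$, are independent and equidistributed, by the prime number theorem in arithmetic progressions. Hence the truncated logarithms have the limit distribution of $\sum_{p\le y}G_p$.

These limit distributions are tight as $y\to\infty$, for $r=2$ and $r=4$ separately. So \eqref{approx} and \eqref{trunc} show that $\log L(\Sym^r_f,\sigma)-\log L_y\to0$ in probability, as first $Q\to\infty$ and then $y\to\infty$. Proposition \ref{density} now gives the formula of Theorem \ref{main} for bounded continuous $\Psi$. It extends to intervals because the limit has a density. If $\xi=0$ the signs $\chi_q(p)$ play no role, so the convergence holds along the non-exceptional levels individually. \qed

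\end{document}
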